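\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{sit}[thm]{}

\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Gm}{{\mathbb G}_{\mathrm m}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\bk}{\bar\kappa}
\newcommand{\id}{\operatorname{id}}

\title{The $\A^1$-homotopy types of smooth affine surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\it Mathematics Subject Classification}: 14F42, 14R05, 14R25.\\
\mbox{\hspace{11pt}}{\it Key words}: $\A^1$-homotopy, $\A^1$-fibration,
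multiple fiber, affine surface}

\begin{document}

\begin{abstract}
We classify smooth complex affine surfaces up to $\A^1$-weak
equivalence. A surface of non-negative logarithmic Kodaira dimension
is determined by its $\A^1$-homotopy type. Every other surface carries
an $\A^1$-fibration. If it is not dominated by the affine plane, then
its $\A^1$-homotopy type records exactly the base curve and the
multiplicities of the fiber components. If it is dominated by the
plane, then this type depends only on the fundamental group and the
second Betti number, and we give an explicit model for it. In
particular, a smooth affine surface is $\A^1$-connected if and only if
it is simply connected and dominated by the plane. It is then
equivalent to a wedge of projective lines.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic problem in the homotopy theory of Morel and Voevodsky
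\cite{MV} is to decide when two smooth varieties are $\A^1$-weakly
equivalent; see \cite{AM,AO}. Asok and Morel \cite{AM} solved it for
projective rational surfaces. For open surfaces, Choudhury and Roy
\cite{CR} showed that in characteristic zero only $\A^2$ is equivalent
to a point. Here we solve the problem for all smooth affine surfaces
over $\C$. We write $\simeq$ for $\A^1$-weak equivalence and $\bk$ for
the logarithmic Kodaira dimension. A surface $X$ is {\em dominated by
$\A^2$} if there is a dominant morphism $\A^2\to X$.

\begin{thm}\label{main}
Two smooth complex affine surfaces $X$ and $Y$ are $\A^1$-weakly
equivalent if and only if one of the following holds.
\begin{enumerate}[(1)]
\item $\bk(X)\ge 0$ and $X\cong Y$.
\item $\bk(X)=\bk(Y)=-\infty$, neither surface is dominated by $\A^2$,
and their weighted bases are isomorphic (see \ref{wbase} below).
\item Both surfaces are dominated by $\A^2$, and they have isomorphic
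fundamental groups and equal second Betti numbers.
\end{enumerate}
\end{thm}

\begin{sit}\label{wbase}
A {\em weighted curve} $(C,M)$ is a smooth connected curve $C$
together with a non-empty finite multiset $M_c$ of positive integers
for every $c\in C$, where $M_c=\{1\}$ for all but finitely many $c$.
Isomorphisms of weighted curves are required to preserve these
multisets. We put
$$
m_c=\min M_c,\qquad d_c=\gcd M_c,\qquad
\chi(C,M)=e(C)-\sum_{c\in C}\Big(1-\frac1{m_c}\Big),
$$
where $e$ is the topological Euler characteristic. We call $(C,M)$
{\em spherical} if $\chi(C,M)>0$. This happens in exactly three cases:
\begin{itemize}
\item $C=\A^1$ and at most one $m_c$ exceeds $1$;
\item $C=\PP^1$ and at most two $m_c$ exceed $1$;
\item $C=\PP^1$ and the $m_c$ exceeding $1$ form a {\em Platonic
triple}, that is, one of $(2,2,n)$ with $n\ge2$, $(2,3,3)$, $(2,3,4)$,
$(2,3,5)$.
\end{itemize}

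A smooth affine surface $X$ with $\bk(X)=-\infty$ has an
$\A^1$-fibration $\pi:X\to C$. Its {\em weighted base} is $(C,M)$,
where $M_c$ lists the multiplicities of the components of $\pi^*(c)$.
The base is spherical if and only if $X$ is dominated by $\A^2$, and
otherwise $\pi$ is unique (Corollary \ref{dom}). Every weighted curve
occurs (Remark \ref{exist}).
\end{sit}

\begin{sit}\label{models}
To $(C,M)$ we associate in Section \ref{s3} a smooth algebraic space
$B(C,M)$ of dimension one. It is obtained from $C$ by replacing each
point $c$ with one point for every entry of $M_c$, the entry being the
ramification index over $C$. Two cases serve as models. We write $B_d$
for this space when $C=\A^1$, $M_0=\{d\}$, and all other weights are
$\{1\}$. Thus $B_d$ is a mapping cone of the $d$-th power map of $\Gm$,
and $B_1=\A^1$. We write $B_{d_1,d_2,d_3}$ when $C=\PP^1$ and the
nontrivial weights are $\{d_1\},\{d_2\},\{d_3\}$.
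\end{sit}

Case (3) of Theorem \ref{main} comes from the following normal form,
which is the main step of the paper.

\begin{thm}\label{normal}
Let $X$ be a smooth affine surface with an $\A^1$-fibration whose
weighted base $(C,M)$ is spherical, and let $r=\sum_c(|M_c|-1)$.
\begin{enumerate}[(a)]
\item If $C=\A^1$, then $X\simeq B_d\vee(\PP^1)^{\vee r}$, where
$d=\max_c d_c$.
\item If $C=\PP^1$ and $d_c=1$ outside two distinct points $c',c''$,
then $X\simeq B_d\vee(\PP^1)^{\vee (r+1)}$, where
$d=\gcd(d_{c'},d_{c''})$.
\item In the remaining case the $d_c$ exceeding $1$ form a Platonic
triple $(d_1,d_2,d_3)$, and
$X\simeq B_{d_1,d_2,d_3}\vee(\PP^1)^{\vee r}$.
\end{enumerate}
The wedges may be formed at any closed point.
\end{thm}

\begin{cor}\label{conn}
For a smooth complex affine surface $X$ the following are equivalent.
\begin{enumerate}[(i)]
\item $X$ is $\A^1$-connected.
\item $X$ is simply connected and dominated by $\A^2$.
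\item $X$ is $\A^1$-weakly equivalent to a wedge of $b_2(X)$ copies
of $\PP^1$.
\end{enumerate}
\end{cor}

\begin{sit}\label{example}
Thus the minima $m_c$ decide whether the weights can be changed within
an $\A^1$-homotopy type. When they can, only the greatest common
divisors and the number of components matter. For instance, take
surfaces $X$ and $Y$ fibered over $\PP^1$ with three degenerate
fibers, of weights
$$
\{2,3\},\ \{3,4\},\ \{5,6\}\qquad\mbox{and}\qquad
\{2,3\},\ \{3,4\},\ \{6,7\},
$$
respectively. Topologically both have the homotopy type of a wedge of
four $2$-spheres. The first base is spherical, so
$X\simeq(\PP^1)^{\vee4}$. The second has $\chi=0$, and all six
multiplicities are $\A^1$-homotopy invariants of $Y$.
\end{sit}

\begin{sit}
Let us compare these results with earlier work. Choudhury and Roy
\cite{CR} proved that an $\A^1$-connected surface has $\bk=-\infty$;
Proposition \ref{rigid0} below sharpens this. Contractibility over
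more general bases is studied in \cite{DMO}, and the relation between
$\A^1$-fibrations and $\A^1$-homotopy types in \cite{CMR}. If $C$ is
$\A^1$ or $\PP^1$ and every fiber has a reduced component, then $X$
contains $\A^2$ and Theorem \ref{normal} follows at once from homotopy
purity \cite{MV}. The difficulty lies in the fibers without reduced
components.

The factorization of an $\A^1$-fibration through a non-separated curve
goes back to Danielewski and Fieseler \cite{Fi}. For multiple fibers
it is due to Dubouloz \cite{Du}, and algebraic spaces of this kind
were used in $\A^1$-homotopy theory by Dubouloz and Fasel \cite{DF}.
We reprove the factorization in the form that we need. The use of
minimal multiplicities follows Campana \cite{Ca}. The technique of
normalizing a degenerate fiber by successive shifts of its components
appears in \cite[\S4]{FKZ}, where the shifts are isomorphisms of
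Gizatullin surfaces. Our shifts are homotopies and change the
multiplicities. They are algebraic counterparts of handle slides.
\end{sit}

Section \ref{s2} collects the background, and Section \ref{s3} reduces
$\A^1$-fibered surfaces to the spaces $B(C,M)$. In Section \ref{s4} we
prove the rigidity statements behind cases (1) and (2) of Theorem
\ref{main}. In Section \ref{s5} we construct the shifts and prove
Theorem \ref{normal}. Theorem \ref{main} and its corollaries are
deduced in Section \ref{s6}.

\section{Preliminaries}\label{s2}

The ground field is $\C$. Varieties are irreducible and separated.
Fundamental groups and Betti numbers refer to the classical topology.

\subsection{The $\A^1$-homotopy category}

\begin{sit}\label{H}
Let $\Sm$ be the category of smooth separated schemes of finite type.
A {\em sheaf} is a Nisnevich sheaf of sets on $\Sm$. Varieties and
algebraic spaces are identified with the sheaves they represent. We
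denote by $[Y,Z]$ the set of morphisms in the unpointed
$\A^1$-homotopy category $\cH$. The following facts are taken from
\cite[\S\S2--3]{MV}; for (H6) see also \cite{DI}.
\begin{enumerate}
\item[(H1)] The pushout of a diagram of sheaves $Y\leftarrow A\to D$
with $A\to D$ injective is a homotopy pushout. In particular, a
morphism of such diagrams whose three components are $\A^1$-weak
equivalences induces an $\A^1$-weak equivalence of the pushouts.
\item[(H2)] Let $V\in\Sm$, let $U\subseteq V$ be open, and let
$V'\to V$ be an \'etale morphism in $\Sm$ which is an isomorphism over
$(V\setminus U)_{\rm red}$. Then $V$ is the pushout of
$U\leftarrow U\times_VV'\to V'$ in the category of sheaves.
\item[(H3)] A Zariski locally trivial $\A^1$-bundle in $\Sm$ is an
$\A^1$-weak equivalence.
\item[(H4)] Call a sheaf $\cF$ {\em $\A^1$-invariant} if
$\cF(U)\to\cF(U\times\A^1)$ is bijective for all $U\in\Sm$. Then
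$[Y,\cF]=\operatorname{Hom}(Y,\cF)$ for every sheaf $Y$, and
$\pi_0^{\A^1}(\cF)=\cF$.
\item[(H5)] The map $Y\to\pi_0^{\A^1}(Y)$ is an epimorphism of
sheaves. By definition, $Y$ is {\em $\A^1$-connected} if its target is
a point.
\item[(H6)] Taking complex points extends to a functor from $\cH$ to
the ordinary homotopy category which preserves homotopy pushouts.
\end{enumerate}
Two morphisms $U\to Y$ are called {\em homotopic} if they are joined
by a finite chain of morphisms $U\times\A^1\to Y$.
\end{sit}

\subsection{Fibrations by affine lines}

\begin{sit}\label{S}
An {\em $\A^1$-fibration} on a smooth affine surface is a surjective
morphism onto a smooth curve which is a trivial $\A^1$-bundle over a
dense open subset. We use four classical results.
\begin{enumerate}
\item[(S1)] If $Y\to X$ is a dominant morphism of smooth varieties of
the same dimension, then $\bk(Y)\ge\bk(X)$. Moreover,
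$\bk(U\times\A^1)=-\infty$ \cite[Ch.~11]{Ii}.
\item[(S2)] A smooth affine surface has $\bk=-\infty$ if and only if
it has an $\A^1$-fibration (Fujita, Miyanishi and Sugie; see
\cite{MS} and \cite[Ch.~3]{Mi}).
\item[(S3)] Every fiber of such a fibration, with its reduced
structure, is a disjoint union of affine lines \cite[Ch.~3]{Mi}.
\item[(S4)] A flat affine surjective morphism of finite type onto a
smooth curve, with generic fiber $\A^1$ and all fibers geometrically
integral, is a Zariski locally trivial $\A^1$-bundle \cite{KM}.
\end{enumerate}
\end{sit}

\subsection{Handles}

\begin{defi}
A {\em germ} is a smooth connected curve $D$ with a closed point $o$,
its {\em center}. We put $D^*=D\setminus\{o\}$. An {\em \'etale
neighborhood} of $(D,o)$ is a germ $(D',o')$ with an \'etale morphism
$D'\to D$ such that $o'$ is the only point over $o$. For a sheaf $Y$
and a morphism $\varphi:D^*\to Y$ we let
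$$
Y[\varphi]=Y\sqcup_{D^*}D,
$$
and we say that $Y[\varphi]$ is obtained by {\em attaching a handle}
along $\varphi$. Several handles can be attached to $Y$ in any order,
and the result is written $Y[\varphi_1,\dots,\varphi_n]$.
\end{defi}

\begin{lem}\label{handle}
\begin{enumerate}[(a)]
\item Replacing $D$ by an \'etale neighborhood does not change the
sheaf $Y[\varphi]$.
\item If $\varphi_0,\varphi_1:D^*\to Y$ are homotopic, then
$Y[\varphi_0]\simeq Y[\varphi_1]$.
\item If $(D,o)=(\A^1,0)$ and $\varphi$ is constant with value
$y\in Y(\C)$, then $Y[\varphi]\simeq Y\vee\PP^1$, the wedge being
formed at $y$.
\end{enumerate}
\end{lem}

\begin{proof}
By (H2) we have $D=D^*\sqcup_{D'^*}D'$, which gives (a). In (b) we may
assume that $\varphi_0,\varphi_1$ are the restrictions to $t=0,1$ of a
single morphism $D^*\times\A^1\to Y$. By (H1), both $Y[\varphi_0]$ and
$Y[\varphi_1]$ map by $\A^1$-weak equivalences to
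$Y\sqcup_{D^*\times\A^1}(D\times\A^1)$. In (c) we have
$Y[\varphi]=Y\vee(\A^1/\Gm)$, and
$\PP^1\to\PP^1/(\PP^1\setminus\{0\})=\A^1/\Gm$ is an $\A^1$-weak
equivalence.
\end{proof}

\section{The space of fiber components}\label{s3}

In this section we construct $B(C,M)$ by attaching handles to an open
part of $C$. We then show that it has the $\A^1$-homotopy type of any
surface with weighted base $(C,M)$.

\subsection{Construction}

\begin{sit}\label{standard}
Let $c\in C$, and let $x$ be a function with divisor $c$ on an affine
neighborhood $C'$ of $c$. The {\em standard germ of index $m$} over
$c$ is the curve $\{s^m=x\}\subseteq C'\times\A^1$, centered at
$(c,0)$.

Let $p:(D,o)\to(C,c)$ be any non-constant morphism whose ramification
index at $o$ is divisible by $m$. Then $x\circ p$ has an $m$-th root
on an \'etale neighborhood $D'$ of $(D,o)$, so $D'\to C$ factors
through the standard germ. If the index equals $m$ then, after
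shrinking, $D'$ is an \'etale neighborhood of the standard germ too.
\end{sit}

\begin{defi}\label{defB}
Given $(C,M)$, choose a finite set $\Sigma\subseteq C$ outside which
$M_c=\{1\}$, and put $C^\circ=C\setminus\Sigma$. For every
$c\in\Sigma$ and every entry $m$ of $M_c$ choose a germ $(D_i,o_i)$
and a morphism $p_i:(D_i,o_i)\to(C,c)$ with ramification index $m$ at
$o_i$ which restricts to an \'etale map $D_i^*\to C^\circ$. We set
$$
B(C,M)=C^\circ[p_1,\dots,p_n].
$$
The $p_i$ define a projection $B(C,M)\to C$, which is an isomorphism
over $C^\circ$.
\end{defi}

By \ref{standard} and Lemma \ref{handle}(a) the result does not depend
on the germs. By (H2) it does not change when $\Sigma$ is enlarged. In
particular,
$$
B_m=\Gm[\,s\mapsto s^m\,],\qquad\mbox{with germ }(\A^1,0).
$$

\begin{lem}\label{space}
The sheaf $B=B(C,M)$ is represented by a smooth algebraic space of
finite type. The complement of $C^\circ$ in $B$ consists of one closed
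point $b_i$ for each handle. The map $D_i\to B$ is \'etale and is an
isomorphism over $b_i$.
\end{lem}

\begin{proof}
Let $T=C^\circ\sqcup\bigsqcup D_i$ and
$T^*=C^\circ\sqcup\bigsqcup D_i^*$. As $T^*\to C^\circ$ is \'etale and
separated, the diagonal is open and closed in
$T^*\times_{C^\circ}T^*$. Hence
$$
R=\Delta_T\sqcup\big((T^*\times_{C^\circ}T^*)\setminus\Delta_{T^*}\big)
$$
is an \'etale equivalence relation on $T$. The algebraic space
$B'=T/R$ has all the stated properties, and there is a natural
morphism of sheaves $B\to B'$.

Let $S$ be a henselian local scheme. A morphism $S\to B'$ either
factors through $C^\circ$ or sends the closed point to some $b_i$. In
the second case it lifts uniquely to $D_i$, because $D_i\to B'$ is
\'etale and is an isomorphism over $b_i$. Thus
$$
B'(S)=C^\circ(S)\sqcup\bigsqcup_i\big(D_i(S)\setminus D_i^*(S)\big),
$$
and $B\to B'$ is bijective on all stalks.
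\end{proof}

We denote by $\operatorname{ram}_v f$ the ramification index of a
non-constant morphism of curves $f$ at a point $v$.

\begin{lem}\label{lift}
Let $(E,N)$ and $(C,M)$ be weighted curves, and let $f:E\to C$ be
non-constant. Suppose that for all $v\in E$ and $n\in N_v$ the number
$n\cdot\operatorname{ram}_vf$ is divisible by an entry of $M_{f(v)}$.
Then $f$ lifts to a morphism $B(E,N)\to B(C,M)$.
\end{lem}

\begin{proof}
Choose the finite sets in Definition \ref{defB} so that
$E^\circ=f^{-1}(C^\circ)$. Let $q:D\to E$ be a handle of $B(E,N)$. By
\ref{standard}, after passing to an \'etale neighborhood, $f\circ q$
factors through a handle $D_i\to C$ of $B(C,M)$, with $D^*$ mapping
into $D_i^*$. These maps and $f:E^\circ\to C^\circ$ induce a morphism
of the pushouts.
\end{proof}

\subsection{From surfaces to weighted curves}

\begin{prop}[cf.\ \cite{Fi,Du}]\label{reduce}
An $\A^1$-fibration $\pi:X\to C$ with weighted base $(C,M)$ factors
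through a morphism $X\to B(C,M)$. This morphism is an \'etale locally
trivial $\A^1$-bundle and an $\A^1$-weak equivalence.
\end{prop}

\begin{proof}
Choose $\Sigma$ so that $X^\circ=\pi^{-1}(C^\circ)$ is a trivial
bundle over $C^\circ$. Let $F$ be a component of multiplicity $m$ of
the fiber over $c\in\Sigma$. Take $C'$ and $x$ as in \ref{standard},
with $C'\cap\Sigma=\{c\}$, and let $D_F$ be the standard germ of index
$m$.

Remove from $\pi^{-1}(C')$ the other components over $c$. By (S3) this
leaves an affine surface $X'\supseteq F$, on which $x\circ\pi$ has
divisor $mF$. Locally $x\circ\pi=uy^m$, where $y$ is an equation of
$F$ and $u$ is a unit. The normalization of $X'\times_{C'}D_F$ is
therefore given locally by $(s/y)^m=u$. It is finite and \'etale over
$X'$. Since $F\cong\A^1$, the preimage of $F$ consists of $m$ disjoint
copies of $F$, and $s$ vanishes simply along each of them. Remove all
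but one of these copies, and call the resulting affine surface $X_F$.
By (S4) the map $X_F\to D_F$ is a Zariski locally trivial
$\A^1$-bundle. Let $X_F^*$ be its part over $D_F^*$.

The morphism $\bigsqcup X_F\to X$ is \'etale and is an isomorphism
over $X\setminus X^\circ=\bigsqcup F$. By (H2), $X$ is the pushout of
the upper row of the diagram
$$
\begin{array}{ccccc}
X^\circ&\longleftarrow&\bigsqcup X_F^*&\longrightarrow&\bigsqcup X_F\\
\downarrow&&\downarrow&&\downarrow\\
C^\circ&\longleftarrow&\bigsqcup D_F^*&\longrightarrow&\bigsqcup D_F.
\end{array}
$$
The pushout of the lower row is $B=B(C,M)$. By (H3) and (H1) the
induced morphism $X\to B$ is an $\A^1$-weak equivalence. Finally,
$X_F\to X\times_BD_F$ is a morphism of \'etale $X$-schemes which is
bijective on closed points. It is thus an isomorphism, and $X\to B$ is
\'etale locally trivial.
\end{proof}

\begin{rem}\label{exist}
Every weighted curve is the base of a smooth affine surface. Since
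removing fibers preserves affineness, we may assume that $C$ is
projective. The graph $S\subseteq C\times\PP^1$ of a non-constant
function is an ample section. For each $c\in\Sigma$ and each entry $m$
of $M_c$, blow up a new point of the fiber over $c$ away from $S$.
Next blow up, $m-1$ times, the point where the last exceptional curve
meets the proper transform of the fiber. Finally blow up a general
point of the last exceptional curve. This creates a component $F$ of
multiplicity $m$.

Let $\Delta$ be the union of $S$ and all fiber components over
$\Sigma$ other than the curves $F$. Then $\Delta$ is connected, meets
every curve, and contains $S$, which has $S^2>0$. By the
Nakai--Moishezon criterion it supports an ample divisor. Its
complement is the required surface.
\end{rem}

\subsection{Spherical curves}

\begin{lem}\label{hurwitz}
If there is a morphism $\A^1\to B(C,M)$ whose projection to $C$ is not
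constant, then $(C,M)$ is spherical.
\end{lem}

\begin{proof}
The projection extends to a morphism $f:\PP^1\to\bar C$ of some degree
$n\ge1$ onto the smooth completion of $C$. So $\bar C=\PP^1$. Put
$m_c=\infty$ for $c\in\bar C\setminus C$. By Lemma \ref{space},
$f|\A^1$ factors \'etale locally through $C^\circ$ or a handle. Hence
$\operatorname{ram}_vf\ge m_{f(v)}$ for all $v\in\A^1$, and at most
$n/m_c$ points of $\A^1$ lie over any $c\in\bar C$. Allowing for the
point $\infty\in\PP^1$, the Hurwitz formula gives
$$
2n-2\ \ge\sum_{m_c>1}\big(n-|f^{-1}(c)|\big)\ \ge\
n\sum_{c\in\bar C}\Big(1-\frac1{m_c}\Big)-1 .
$$
This says that $n\,\chi(C,M)\ge1$.
\end{proof}

The {\em core} of $B(C,M)$ is the space $B^0=B(C,M^0)$, where
$M^0_c=\{m_c\}$. Choosing a minimal entry in each $M_c$, we regard it
as an open subspace of $B(C,M)$.

\begin{lem}\label{chart}
Let $(C,M)$ be spherical. For every $c\in C$ there is a morphism
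$f_c:\A^1\to C$ with $f_c(0)=c$ and $\operatorname{ram}_0f_c=1$ which
lifts to a morphism
$$
\psi_c:B_{m_c}\to B^0 .
$$
Moreover, any two closed points of $B^0$ are homotopic.
\end{lem}

\begin{proof}
By Lemma \ref{lift} the lift exists provided that
\begin{equation}\label{div}
m_{f_c(v)}\ \mbox{ divides }\ \operatorname{ram}_vf_c
\qquad\mbox{for all } v\in\A^1\setminus\{0\}.
\end{equation}
In the first two cases of \ref{wbase}, choose a coordinate so that
$\A^1\subseteq C$ and $m_c=1$ for $c\ne0,\infty$. Then we can take
$$
f_0(v)=v,\qquad f_\infty(v)=1/v,\qquad
f_c(v)=c\,(1+v)^{m_0}\quad(c\ne0,\infty),
$$
where $f_\infty$ is needed only if $C=\PP^1$.

In the Platonic case there is a Galois covering $q:\PP^1\to C$, with
dihedral, tetrahedral, octahedral or icosahedral group, whose
ramification index at every point over any $c'\in C$ is $m_{c'}$. The
stabilizer of a point over $c$ is cyclic of order $m_c$. Choose a
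coordinate $u$ which vanishes at this point and in which the
stabilizer acts by roots of unity. Then $q(u)=f_c(u^{m_c})$ for a
rational function $f_c$ which is unramified at $0$. Since
$u\mapsto u^{m_c}$ is \'etale over $\Gm$, condition (\ref{div}) holds.

The handle $\A^1\to B_{m_c}$ followed by $\psi_c$ is a morphism
$\A^1\to B^0$. Its image contains the point over $c$ and all but
finitely many points of $C^\circ$. Any two such images meet, which
proves the last assertion.
\end{proof}

\begin{cor}\label{dom}
Let $\pi:X\to C$ be an $\A^1$-fibration with weighted base $(C,M)$.
Then $X$ is dominated by $\A^2$ if and only if $(C,M)$ is spherical.
If it is not, then $\pi$ is the only $\A^1$-fibration on $X$, up to an
isomorphism of the base.
\end{cor}

\begin{proof}
If $(C,M)$ is spherical, Lemma \ref{chart} gives a morphism
$\A^1\to B(C,M)$ dominating $C$. The pullback of the bundle in
Proposition \ref{reduce} is an $\A^1$-bundle over $\A^1$. It is
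trivial and dominates $X$. If $(C,M)$ is not spherical, then by Lemma
\ref{hurwitz} every morphism $\A^1\to X$ has its image in a fiber of
$\pi$. Both remaining assertions follow.
\end{proof}

\section{The rigid cases}\label{s4}

The two results of this section are proved by mapping the variety to a
suitable $\A^1$-invariant sheaf.

\subsection{Non-negative Kodaira dimension}
The first result holds in any dimension and does not require
affineness.

\begin{prop}\label{rigid0}
Let $X$ and $Y$ be smooth varieties of the same dimension $n\ge1$, and
suppose that $\bk(X)\ge0$. Then $X$ is not $\A^1$-connected. If
$X\simeq Y$, then $X\cong Y$.
\end{prop}

\begin{proof}
For connected $U\in\Sm$ put
$$
\cF_X(U)=\{\mbox{dominant morphisms }U\to X\}\sqcup\{*\},
$$
and extend this to disjoint unions by taking products. Sending all
non-dominant morphisms to $*$ makes $\cF_X$ a quotient presheaf of
$X$. We denote the quotient map by $q_X$. Dominance is preserved and
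detected by restriction to any non-empty connected \'etale $U$-scheme,
and any two such schemes have non-empty fiber product over $U$. So
$\cF_X$ is a sheaf.

We claim that it is $\A^1$-invariant. Let $h:U\times\A^1\to X$ be
dominant and suppose that it depends on the second variable $t$. At a
general point $dh$ is surjective and $\partial h/\partial t\ne0$.
Hence $h$ remains dominant on $U'\times\A^1$ for a suitable smooth
subvariety $U'\subseteq U$ of dimension $n-1$. This contradicts (S1)
and proves the claim. In particular $q_X$ factors through
$\pi_0^{\A^1}(X)$. As it separates the generic point of $X$ from the
closed points, $X$ is not $\A^1$-connected.

Now let $\alpha\in[X,Y]$ and $\beta\in[Y,X]$ be mutually inverse. By
(H4), $q_X\beta$ is an element of $\cF_X(Y)$. It differs from $*$,
since $q_X\beta\alpha=q_X$ does. Thus $q_X\beta=q_Xg$ for a dominant
morphism $g:Y\to X$. By (S1) we get $\bk(Y)\ge0$. By symmetry,
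$q_Y\alpha=q_Yf$ for a dominant morphism $f:X\to Y$.

As the dimensions agree, composition with $g$ takes non-dominant
morphisms to non-dominant ones. So $g$ induces $\bar g:\cF_Y\to\cF_X$
with $\bar gq_Y=q_Xg$. In $\cH$ we then have
$$
q_Xgf=\bar gq_Yf=\bar gq_Y\alpha=q_Xg\alpha=q_X\beta\alpha=q_X .
$$
By (H4) this means that $gf=\id_X$. In the same way $fg=\id_Y$.
\end{proof}

\subsection{Non-spherical bases}

\begin{prop}\label{rigid1}
If $(C,M)$ is not spherical, then $B=B(C,M)$ is $\A^1$-invariant.
\end{prop}

\begin{proof}
Given $U\in\Sm$ and $h:U\times\A^1\to B$, put $h'(u,t)=h(u,0)$. We
have to show that $h=h'$. Since $B$ need not be locally separated, it
is not enough to compare values at points.

Fix a closed point $u\in U$ and let $\ell=\{u\}\times\A^1$. By Lemma
\ref{hurwitz} the projection of $h(\ell)$ to $C$ is a point $c$. As
this holds for every $u$, the morphisms $h$ and $h'$ have the same
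projection to $C$. The fiber of $B$ over $c$ is a finite set of closed
points, so $h$ and $h'$ map $\ell$ to one and the same point $b$.
Enlarging $\Sigma$, we may assume that $b$ is the center of a standard
germ $D=\{s^m=x\}$.

By Lemma \ref{space}, the restrictions of $h$ and $h'$ to every
infinitesimal neighborhood of $\ell$ lift uniquely to $D$. These lifts
are determined by the pullbacks of $s$, which are elements
$$
\sigma,\sigma'\in\C[t][[u_1,\dots,u_k]],\qquad\sigma'=\sigma|_{t=0}.
$$
Here $u_1,\dots,u_k$ are local coordinates at $u$. Since the
projections to $C$ agree, $\sigma^m=\sigma'^m$. The ring is a domain,
so $\sigma=\zeta\sigma'$ for a root of unity $\zeta$. Setting $t=0$
gives $\sigma'=\zeta\sigma'$, whence $\sigma=\sigma'$.

The equalizer $E\to U\times\A^1$ of $h$ and $h'$ is a monomorphism of
schemes of finite type. We have shown that every infinitesimal
neighborhood of every closed point factors through it. It is therefore
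\'etale and surjective, and hence an isomorphism.
\end{proof}

\begin{cor}\label{recover}
If $(C,M)$ and $(C',M')$ are not spherical and
$B(C,M)\simeq B(C',M')$, then $(C,M)\cong(C',M')$.
\end{cor}

\begin{proof}
By Proposition \ref{rigid1} and (H4) the two sheaves are isomorphic.
Both are quotients of objects of $\Sm$ by \'etale equivalence
relations in $\Sm$, so they are isomorphic as algebraic spaces. Now
$B=B(C,M)$ determines $(C,M)$. Indeed, $\bar C$ is the smooth
projective model of the function field of $B$, and $C$ is the image of
the resulting morphism $B\to\bar C$. The multiset $M_c$ lists the
ramification indices of this morphism at the points over $c$.
\end{proof}

\section{Shifting handles}\label{s5}

Over a spherical base we show that the index of a handle matters only
modulo the smallest index over the same point. This allows us to run
the Euclidean algorithm on each $M_c$.

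\subsection{The elementary shift}
For $a\in\Z$ we consider the morphism
$$
\varphi_a:\Gm\to\Gm\subseteq B_m,\qquad\tau\mapsto\tau^a .
$$
The obvious attempt to join $\varphi_a$ to $\varphi_{a+m}$ is the
function $\tau^a(1-t+t\tau)^m$. In general it does not lift to $B_m$,
because $\tau^a$ has no $m$-th root along its zero locus. We therefore
replace the linear factor by a norm.

\begin{lem}\label{shift}
For all $m\ge1$ and $a\in\Z$, the morphisms $\varphi_a$ and
$\varphi_{a+m}$ from $\Gm$ to $B_m$ are homotopic.
\end{lem}

\begin{proof}
On $V=\Gm\times\A^1$, with coordinates $(\tau,t)$, consider
$$
N=(1-t)^m+\tau t^m,\qquad Z=\{N=0\}.
$$
On $Z$ we have $t\ne0,1$ and $\tau=-((1-t)/t)^m$. So $t$ maps $Z$
isomorphically onto $\A^1\setminus\{0,1\}$. On the \'etale covering
$\tilde V=\{\theta^m=\tau\}$ of $V$ we have
$$
N=\prod_{\varepsilon^m=-1}\big(\theta t-\varepsilon(1-t)\big).
$$
The zero loci of the $m$ factors are disjoint, and each maps
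isomorphically onto $Z$. Remove all but one of them from $\tilde V$,
and call the result $V'$. Then $V'\to V$ is \'etale and is an
isomorphism over $Z$. Consider the morphisms
$$
\tau^aN^m:V\setminus Z\to\Gm\qquad\mbox{and}\qquad
\theta^aN:V'\to\A^1 .
$$
Over $V\setminus Z$ the first is the $m$-th power of the second. By
(H2) they glue to a morphism $h:V\to\Gm[s\mapsto s^m]=B_m$. The curves
$t=0$ and $t=1$ avoid $Z$, and $N$ equals $1$ on the first and $\tau$
on the second. Hence $h(\tau,0)=\tau^a$ and $h(\tau,1)=\tau^{a+m}$.
\end{proof}

\subsection{Changing the multiplicities}

\begin{sit}\label{surplus}
Let $(C,M)$ be spherical. Call an entry of $M_c$ {\em surplus} if it
is not the minimal entry chosen for the core $B^0$. There are
$r=\sum_c(|M_c|-1)$ surplus entries, say $a_j\in M_{c_j}$ for
$j=1,\dots,r$.

Let $f_c$ and $\psi_c$ be as in Lemma \ref{chart}. For $a>0$ the map
$\tau\mapsto f_c(\tau^a)$ sends $0$ to $c$ with ramification index
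$a$. On a small punctured Zariski neighborhood of $0$ it is an \'etale
map to $C^\circ$ and coincides with $\psi_c\circ\varphi_a$. By Lemma
\ref{handle}(a), attaching the germ $(\A^1,0)$ along
$\psi_c\circ\varphi_a:\Gm\to B^0$ thus amounts to adding an entry $a$
over $c$. This holds for every $a>0$, including $a<m_c$. In
particular,
\begin{equation}\label{pres}
B(C,M)=B^0[\psi_{c_1}\circ\varphi_{a_1},\dots,
\psi_{c_r}\circ\varphi_{a_r}].
\end{equation}
\end{sit}

\begin{prop}\label{euclid}
Let $(C,M)$ be spherical. There is a spherical weighted curve $(C,M')$
with $B(C,M)\simeq B(C,M')$ such that
$$
|M'_c|=|M_c|\qquad\mbox{and}\qquad\min M'_c=\gcd M'_c=\gcd M_c
\qquad\mbox{for all } c\in C.
$$
\end{prop}

\begin{proof}
We use induction on $\sum_c(m_c-1)$. If $m_c$ divides every entry of
$M_c$ for all $c$, there is nothing to prove. Otherwise let $a\in M_c$
be an entry which is not divisible by $m_c$, and let $a'$ be its
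residue, $0<a'<m_c$. By Lemma \ref{shift} the morphisms
$\psi_c\circ\varphi_a$ and $\psi_c\circ\varphi_{a'}$ are homotopic. By
(\ref{pres}) and Lemma \ref{handle}(b), replacing $a$ by $a'$ does not
change the $\A^1$-homotopy type of $B(C,M)$. This replacement
preserves $|M_c|$ and $\gcd M_c$, and it lowers $m_c$. So $\chi$
increases, the new weighted curve is again spherical, and the
induction hypothesis applies.
\end{proof}

Using negative exponents we can also move handles from one point of
the base to another.

\begin{lem}\label{reverse}
Let $C=\PP^1$, and suppose that $m_c=1$ for $c\ne0,\infty$. Then
$B(\PP^1,M)\simeq B(\A^1,M')$, where $M'_c=M_c$ for $c\ne0$ and
$$
|M'_0|=|M_0|+|M_\infty|,\qquad\gcd M'_0=\gcd(d_0,d_\infty).
$$
The weighted curve $(\A^1,M')$ is spherical.
\end{lem}

\begin{proof}
Let $Y=B(\A^1,M|\A^1)$. Its core is $B_{m_0}$. The space $B(\PP^1,M)$
is obtained from $Y$ by attaching, for each entry $b$ of $M_\infty$, a
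handle along $\varphi_{-b}:\Gm\to B_{m_0}\subseteq Y$. Choose $b'>0$
with $b'\equiv-b\pmod{m_0}$. By Lemmas \ref{shift} and \ref{handle}(b)
we may attach it along $\varphi_{b'}$ instead. This adds an entry $b'$
to $M_0$. The formula for the greatest common divisor holds because
$m_0\in M_0$. Finally, $\min M'_c=1$ for all $c\ne0$, so $(\A^1,M')$
is spherical.
\end{proof}

\subsection{The normal form}

\begin{proof}[Proof of Theorem \ref{normal}]
By Proposition \ref{reduce} we have $X\simeq B(C,M)$. By Proposition
\ref{euclid} we may assume that $m_c=d_c$ for all $c$; this changes
neither $r$ nor the numbers $d_c$. The three cases of the theorem are
now the three cases listed in \ref{wbase}.

In cases (a) and (c) the core $B^0$ is $B_d$ and $B_{d_1,d_2,d_3}$,
respectively. Every surplus entry $a_j$ is divisible by $m_{c_j}$. By
Lemma \ref{shift} the attaching map $\psi_{c_j}\circ\varphi_{a_j}$ in
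(\ref{pres}) is homotopic to $\psi_{c_j}\circ\varphi_0$, which is
constant. By Lemma \ref{chart} it is then homotopic to the constant
map to any prescribed closed point of $B^0$. Lemma \ref{handle}(b),(c)
gives $B(C,M)\simeq B^0\vee(\PP^1)^{\vee r}$.

In case (b) we place $c'$ at $0$ and $c''$ at $\infty$ and apply Lemma
\ref{reverse}. The result is a spherical weighted curve with base
$\A^1$ and $r+1$ surplus entries. Its weight over $0$ has greatest
common divisor $\gcd(d_{c'},d_{c''})$. Proposition \ref{euclid} and
the argument for case (a) complete the proof.
\end{proof}

\section{Applications}\label{s6}

\subsection{The classification theorem}

\begin{lem}\label{top}
The models in Theorem \ref{normal} are determined by the fundamental
groups and the second Betti numbers of their complex realizations.
These fundamental groups are finite.
\end{lem}

\begin{proof}
By (H6) and excision, a handle of index $m$ over $c$ is realized as a
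$2$-cell attached along the $m$-th power of a small loop around $c$.
Thus $B_d\vee(\PP^1)^{\vee k}$ has $\pi_1=\Z/d\Z$ and $b_2=k$. The
model $B_{d_1,d_2,d_3}\vee(\PP^1)^{\vee k}$ has
$$
\pi_1=\langle\gamma_1,\gamma_2,\gamma_3\mid
\gamma_1^{d_1}=\gamma_2^{d_2}=\gamma_3^{d_3}
=\gamma_1\gamma_2\gamma_3=1\rangle .
$$
For the four kinds of Platonic triples this is the dihedral group of
order $2n$, $A_4$, $S_4$ and $A_5$, respectively. These groups are
finite, non-cyclic and pairwise non-isomorphic. The Euler
characteristic of this model is $k+2$, so $b_2=k+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Condition (1) clearly implies $X\simeq Y$. Condition (2) implies it by
Proposition \ref{reduce}. If (3) holds, then by (S1), (S2) and
Corollary \ref{dom} both surfaces have $\A^1$-fibrations with
spherical bases. By Theorem \ref{normal}, (H6) and Lemma \ref{top}
they are equivalent to the same model.

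Conversely, assume that $X\simeq Y$. If one of the surfaces has
$\bk\ge0$, then (1) holds by Proposition \ref{rigid0}. Otherwise both
have $\A^1$-fibrations. If both are dominated by $\A^2$, then (3)
holds by (H6).

There remains the case where one of them, say $X$, has a non-spherical
base $(C,M)$. By Propositions \ref{reduce} and \ref{rigid1} and by
(H4), the equivalence $Y\simeq B(C,M)$ is given by a morphism, which
identifies $B(C,M)$ with $\pi_0^{\A^1}(Y)$. By (H5) this morphism is
surjective on closed points. If $Y$ were dominated by $\A^2$, some
line in $\A^2$ would give a morphism $\A^1\to B(C,M)$ dominating $C$,
contrary to Lemma \ref{hurwitz}. So the base of $Y$ is not spherical
either, and (2) follows from Corollaries \ref{dom} and \ref{recover}.
\end{proof}

\subsection{$\A^1$-connected surfaces}

\begin{proof}[Proof of Corollary \ref{conn}]
(i)$\Rightarrow$(ii). By Proposition \ref{rigid0} we have
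$\bk(X)=-\infty$. If the base were not spherical, then
$\pi_0^{\A^1}(X)=B(C,M)$ by Proposition \ref{rigid1}, and this is not
a point. So $X$ is dominated by $\A^2$, and $G=\pi_1(X)$ is finite by
Theorem \ref{normal} and Lemma \ref{top}.

That $G$ is trivial follows by a standard argument (cf.\
\cite[\S4]{AM}). The groupoid of \'etale $G$-torsors satisfies descent
and, over $\C$, does not change on passing from $U$ to $U\times\A^1$.
So the universal covering of $X$ defines a map
$\pi_0^{\A^1}(X)(K)\to H^1(K,G)$, where $K=\C(X)$. A closed point goes
to the trivial class. The generic point goes to the class of a field
extension with Galois group $G$. Hence (i) forces $G=1$.

(ii)$\Rightarrow$(iii). By the proof of Lemma \ref{top}, the only
simply connected models are $B_1\vee(\PP^1)^{\vee k}$, and $B_1=\A^1$.

(iii)$\Rightarrow$(i). A wedge of copies of $\A^1/\Gm$ is a quotient
of a disjoint union of affine lines, each passing through the base
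point. It is $\A^1$-connected by (H5).
\end{proof}

In each case of Theorem \ref{normal} we have $b_2(X)=r$ if $C=\A^1$,
and $b_2(X)=r+1$ if $C=\PP^1$. If $X$ is $\A^1$-contractible, it
follows that $C=\A^1$ and that all fibers are reduced and irreducible.
Then $X\cong\A^2$ by (S4), which recovers the complex affine case of
the theorem of \cite{CR}. Taking $b_2=1$ instead, we obtain all smooth
affine surfaces with the homotopy type of the motivic sphere $\PP^1$.

\begin{cor}
A smooth affine surface is $\A^1$-weakly equivalent to $\PP^1$ if and
only if, for some coprime $a,b\ge1$, it has an $\A^1$-fibration of one
of the following kinds:
\begin{enumerate}[(a)]
\item $C=\A^1$, $M_0=\{a,b\}$, and all other weights are $\{1\}$;
\item $C=\PP^1$, $M_0=\{a\}$, $M_\infty=\{b\}$, and all other weights
are $\{1\}$.
\end{enumerate}
\end{cor}

\begin{proof}
By Corollary \ref{conn} the condition is that the base be spherical,
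with $\pi_1=1$ and $b_2=1$. For $C=\A^1$ this means that $r=1$ and all
$d_c=1$. For $C=\PP^1$ it means that $r=0$ and that case (b) of
Theorem \ref{normal} holds with $d=1$.
\end{proof}

\subsection{Gizatullin surfaces}
A smooth affine surface is {\em Gizatullin} if it has a completion
whose boundary is a chain of smooth rational curves. Apart from
$\A^1\times\Gm$, such a surface has an $\A^1$-fibration over $\A^1$
with at most one degenerate fiber; see \cite[\S3.2]{FKZ}. Its
isomorphism class has continuous invariants in general
\cite[\S3.4]{FKZ}. None of them is an $\A^1$-homotopy invariant.

\begin{cor}
Let $X\not\cong\A^1\times\Gm$ be a smooth Gizatullin surface. Then
$\pi_1(X)$ is cyclic of some finite order $d$, and
$X\simeq B_d\vee(\PP^1)^{\vee b_2(X)}$. Two such surfaces are
$\A^1$-weakly equivalent if and only if they have isomorphic integral
homology.
\end{cor}

\begin{proof}
The weighted base is spherical, so Theorem \ref{normal}(a) applies.
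The realization of $B_d\vee(\PP^1)^{\vee k}$ has $H_1=\Z/d\Z$ and
$H_2=\Z^k$.
\end{proof}

\end{document}
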